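\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\BB}{F_{2d}^{\mathrm{BB}}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}

\title[Chow Stability of Type II K3 Degenerations]{Chow Stability of Type II Degenerations of K3 Surfaces and the Baily--Borel Compactification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14J28, 14L24; Secondary 14J10, 14D06}
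\keywords{Polarized K3 surfaces, Chow stability, Kulikov models, Baily--Borel compactification}

\begin{document}
\begin{abstract}
By a theorem of Z.~Li, the Chow quotients for high powers of the polarization compactify the moduli space of polarized K3 surfaces. We study their boundary in every degree, for all large exponents divisible by six. Every Type II degeneration is shown to have a Chow semistable limit which is semi-log canonical, has at most two components, and does not depend on the exponent. This limit is found by maximizing an explicit function of one variable. We deduce that the period map extends to a morphism from the normalized Chow quotient to the Baily--Borel compactification.
\end{abstract}
\maketitle

\section{Introduction}

A GIT compactification becomes useful once its boundary is understood. For curves, Mumford and Gieseker showed that the semistable limits of high pluricanonical embeddings are the stable curves, whatever the exponent \cite{Mum,Gie}. Koll\'ar asked whether the limits also stabilize in higher dimension. Wang and Xu showed that they do not for canonically polarized surfaces \cite{WX}.

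Let $F_{2d}$ be the coarse moduli space of primitively polarized complex K3 surfaces $(X,L)$ of degree $2d$ with at worst ADE singularities. Its Baily--Borel compactification $\BB$ adds finitely many modular curves and finitely many points. These are the limits of degenerations of Type II and Type III, respectively \cite{Sca}. The following is known about geometric compactifications.
\begin{itemize}
\item Shah described the GIT quotients of plane sextics and of quartic surfaces \cite{Sh2,Sh4}. On both, the period map has points of indeterminacy; see \cite{Loo,LO}.
\item Morrison proved a stability theorem in Picard number one \cite{Mor}, and Donaldson's theorem gives the asymptotic Chow stability of every smooth polarized K3 surface \cite{Don}.
\item Stable pairs give compactifications in every degree, once a divisor is chosen on each surface \cite{Laz,AE}.
\item Z.~Li recently proved that all surfaces in $F_{2d}$ are Chow stable under $|rL|$ for $r\ge r_0(d)$ \cite[Theorem~1.1]{Li}. If $Z_{d,r}$ is the closure of their locus in the Chow variety, then $Z_{d,r}/\!\!/\operatorname{SL}_{dr^2+2}$ is a compactification of $F_{2d}$ \cite[Corollary~1.3]{Li}.
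\end{itemize}

Li's theorem leaves open which surfaces appear on the boundary, how they depend on $r$, and how the quotient compares with $\BB$. We take up these questions here. Let $M_{d,r}$ be the normalization of the quotient.

\begin{theorem}\label{thm:BB}
For every $d\ge1$ there is an integer $r_1(d)$ such that, for all $r\ge r_1(d)$ divisible by $6$, the identity of $F_{2d}$ extends to a morphism
\[
 M_{d,r}\longrightarrow\BB .
\]
\end{theorem}

We prove this by finding the semistable limit of every Type II degeneration. In Section~\ref{sec:models} we attach to a Kulikov model of such a degeneration a concave piecewise linear function $f\ge0$ on a compact interval $I$, with $\int_If=d$. A \emph{vertex} is an endpoint of $I$ or a point where $f$ changes slope. After a base change, each vertex $\xi$ gives a filling of the family over which $6L$ extends to an ample line bundle. Its central fiber $X_\xi$ is semi-log canonical with trivial dualizing sheaf, and is
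\begin{itemize}
\item a union of two rational surfaces along an elliptic curve, if $\xi$ is interior;
\item a rational surface with a simple elliptic singularity, if $\xi\in\partial I$ and $f(\xi)=0$;
\item a rational surface with a rational double curve, if $\xi\in\partial I$ and $f(\xi)>0$.
\end{itemize}
Put
\[
 \Theta(x)=f(x)+\frac6d\int_I|x-y|\,f(y)\,dy .
\]
This function is strictly convex between consecutive vertices, so it attains its maximum only at vertices.

\begin{theorem}\label{thm:main}
Let $r\ge r_1(d)$ be divisible by $6$. For every Type II degeneration of polarized K3 surfaces of degree $2d$ and every vertex $\xi$, the surface $X_\xi\subset\PP^{dr^2+1}$ is Chow semistable if and only if $\xi$ maximizes $\Theta$. It is Chow stable if and only if $\xi$ is the only maximizer.
\end{theorem}

In particular, the analogue of Koll\'ar's question has a positive answer in Type II.

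\begin{corollary}\label{cor:limit}
After a finite base change, every Type II degeneration has a semi-log canonical filling which is Chow semistable for all $r\ge r_1(d)$ divisible by $6$. Outside the fibers over the finitely many Type III points of $\BB$, every point of $M_{d,r}$ is represented by an ADE K3 surface or by a surface $X_\xi$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:BB} holds on all of $M_{d,r}$, but we do not determine the semistable surfaces over the Type III points. We have not made $r_1(d)$ explicit.
\end{remark}

\subsection{Strategy of the Proof}
On a smooth K3 surface, the Chow inequality leaves room for error terms. On $X_\xi$ there is no such room for the filtrations by order of vanishing along the elliptic curve. Their weights are differences of values of $\Theta$, and may be zero.

We encode an arbitrary one-parameter subgroup by a convex function on the region under the graph of $f$, following \cite{BC,WN}, and cut the region near a minimum of this function. On the side of the elliptic curve, we estimate the function slice by slice, in a way which is exact for the filtrations above. On the other side we obtain a definite gain, from Riemann--Roch and a count of fixed parts modeled on \cite[\S3.4]{Li}. The case of equality shows that a point of the quotient determines the elliptic curve up to finitely many choices. Since the boundary of $\BB$ has dimension one, Theorem~\ref{thm:BB} follows.

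\subsection{Organization of the paper}
Section~\ref{sec:models} constructs $f$ and the surfaces $X_\xi$. Section~\ref{sec:criterion} expresses Mumford's criterion through a convex function, and Section~\ref{sec:estimates} proves the estimates on the two sides of the cut. The theorems are proved in Section~\ref{sec:proof}.

\section{Models of a Type II Degeneration}\label{sec:models}

In this section, we vary the extension of the polarization across the central fiber and describe the sections of the resulting limits. Piecewise linear densities such as $f$ appear in \cite{Oda,ABE}.

\subsection{Kulikov Models}
Consider a Type II family of smooth polarized K3 surfaces of degree $2d$ over a punctured disc. After a base change, it has a Kulikov model \cite{Kul,PP}, on which we may assume that the polarization extends to a nef line bundle $\cL$ \cite{SB}. The central fiber is a chain $V_0\cup\dots\cup V_s$. The end components are rational, and the others are ruled over an elliptic curve $E$. The double curves $D_k=V_{k-1}\cap V_k\cong E$ are sections of the rulings. They form an anticanonical divisor on each component, and the two self-intersections of $D_k$ add up to zero.

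A $(-1)$-curve on a component meets one double curve and can be flopped across it. If $\cL$ has degree zero on the curve, it remains nef.

\begin{lemma}\label{lem:model}
We may assume that $V_1,\dots,V_{s-1}$ are $\PP^1$-bundles and that $\cL$ has degree zero on their fibers.
\end{lemma}

\begin{proof}
Suppose $\cL$ has degree zero on the fibers of $V_1,\dots,V_{i-1}$. In a reducible fiber of $V_k$, the component meeting $D_k$ is a $(-1)$-curve. Flopping such curves for $k=i-1,\dots,1$ in turn makes these surfaces $\PP^1$-bundles.

Let $i$ be the first index with $0<i<s$ and positive fiber degree. Flop out of $V_i$ all $(-1)$-curves of degree zero meeting $D_i$, until none is left, and make $V_1,\dots,V_{i-1}$ into $\PP^1$-bundles. Replace $\cL$ by $\cL+\sum_k\min(k,i)V_k$. On $V_i$ this adds $-D_i=K_{V_i}+D_{i+1}$. An extremal curve on which this divisor is negative is a fiber or a $(-1)$-curve, meets $D_i$ once, and has positive $\cL$-degree. By the cone theorem the new bundle is nef on $V_i$.

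For $0<k<i$ it has fiber degree zero on $V_k$, so it has the same nonnegative degree on $D_1,\dots,D_i$ and is nef on $V_k$. On $V_0$ we have added $D_1$, so it is nef there too. The fiber degree on $V_i$ has dropped by one, and we conclude by induction.
\end{proof}

\subsection{The Density and the Surfaces \texorpdfstring{$X_\xi$}{X}}
Write $V_-=V_0$, $V_+=V_s$ and $L_\pm=\cL|_{V_\pm}$, and let $D$ denote the double curve on either surface. The divisor $\Xi=\sum_kkV_k$ restricts to $\mp D$ on $V_\pm$ and has degree zero on the rulings.

Let $x$ increase from $0$, and run the minimal model program for $L_+-xD=L_++xK_{V_+}$. It contracts $(-1)$-curves, at integer values of $x$. It ends with a ruled surface or $\PP^2$, at a value $x_+\in\frac16\ZZ$ where the class is zero or a multiple of a ruling. For $0\le x\le x_+$, let $f(x)$ be the degree on $D$ of the nef class reached at time $x$. The same procedure for $L_-+xD$ defines $f$ on an interval $[x_-,0]$. Put $I=[x_-,x_+]$.

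For $x>0$ the slope of $f$ is $-K^2$ of the current surface, and for $x<0$ it is $K^2$. As $K_{V_-}^2+K_{V_+}^2=0$, the function $f$ is concave, with integer slopes in $[-9,9]$. The square of the nef class decreases at the rate $2f$ and ends at zero, so $\int_If=d$. The vertices, and the values of $f$ at them, lie in $\frac16\ZZ$. Hence \emph{only finitely many functions $f$ occur for a given $d$}.

A curve contracted at time $x$ has degree zero for $\cL+x\Xi$. We flop it and move it to the other end of the chain, as in the proof of Lemma~\ref{lem:model}. Between flops, the bundle on that other end changes by positive multiples of $D$ and has degree $f(x)\ge0$ on $D$, so it stays nef. Thus for every $x\in I$ there is a model as in Lemma~\ref{lem:model} on which $\cL+x\Xi$ is nef. The process is reversible, so starting from this model only translates $f$.

For a vertex $\xi$, the class $6(\cL+\xi\Xi)$ is a nef line bundle. By \cite{SB} (see also \cite[\S2]{Laz}), its multiples from the fourth on are globally generated. They contract the model to a projective family whose central fiber $X_\xi$ is semi-log canonical with trivial dualizing sheaf. By Kodaira vanishing and Castelnuovo--Mumford regularity, the multiples from the thirteenth on are very ample on $X_\xi$.

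\begin{example}
The four Type II boundary curves for $d=1$ are represented by the following surfaces \cite[Table~1]{Laz}.
\begin{center}\small
\begin{tabular}{llll}
normalization&$f$&$I$&$\Theta$ at the vertices\\ \hline
two planes&$3-9|x|$&$[-1/3,1/3]$&$2,\ 11/3,\ 2$\\
a quadric&$4-8x$&$[0,1/2]$&$5,\ 2$\\
a del Pezzo surface of degree $2$&$2-2x$&$[0,1]$&$4,\ 4$\\
two del Pezzo surfaces of degree $1$&$1-|x|$&$[-1,1]$&$6,\ 3,\ 6$
\end{tabular}
\end{center}
By Theorem~\ref{thm:main}, the first two are stable and the third is strictly semistable. The fourth is unstable and is replaced by a strictly semistable surface with an $\widetilde E_8$ singularity. This agrees with Shah's four Type II strata for plane sextics \cite{Sh2}.
\end{example}

\subsection{Orders of Vanishing along the Double Curve}\label{sec:pieces}
From now on $r$ is divisible by $6$ and is large in terms of $d$. Terms $o(1)$ and $O(r)$ are uniform in the degeneration and in the weights. Fix a vertex $\xi$, and put
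\[
 X=X_\xi,\qquad A=r(\cL+\xi\Xi),\qquad H=H^0(X,A),\qquad a=dr^2 .
\]
Then $\dim H=a+2$. Let $V$ be one of the surfaces $V_\pm$ on which $A$ is big. These map birationally onto the components of $X$. Reversing the chain if necessary, we take $V=V_+$ and set $n=r(x_+-\xi)\ge r/6$. For $0\le x\le n$, put
\[
 h(x)=rf(\xi+x/r),\qquad \theta(x)=r\Theta(\xi+x/r),\qquad T(x)=\frac1a\int_x^nh .
\]
Differentiation gives
\begin{equation}\label{eq:theta}
 \theta'=h'+6-12T .
\end{equation}
Write $h_j=h(j)$. The slopes of $h$ are integers and its values at vertices are multiples of $r/6$, so
\begin{equation}\label{eq:h}
 \min\{j,\,n-j,\,r/6\}\le h_j=O(r).
\end{equation}

Let $H_V$ be the image of $H$ in $H^0(V,A)$, and let $H_V(j)$ be the subspace of sections vanishing to order at least $j$ along $D$. We call $H_j=H_V(j)/H_V(j+1)$, for $0\le j\le n$, the \emph{pieces}. If $P_x$ is the positive part of $A|_V-xD$, then $H_j\subseteq H^0(D,P_j|_D)$ is a linear system of degree $h_j$ on $D$.

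For $j<n$, the class $P_j$ is nef and big on the corresponding contraction of $V$, where $H^1(P_j-D)=H^1(K+P_j)=0$. The class $P_n$ is zero or a multiple of a ruling, of which $D$ is a bisection. If $\xi=x_-$, the same is true of $A|_{V_-}$. Since $H$ consists of the pairs of sections on $V_-$ and $V_+$ which agree on $D$, there are two kinds of pieces.
\begin{itemize}
\item \emph{Elliptic pieces}: $0<j<n$, or $j=0$ and $\xi$ is interior. Here $H_j$ is complete, of dimension $h_j$.
\item \emph{Rational pieces}: $j=n$, or $j=0$ and $\xi=x_-$. Here $H_j$ is the pullback of $H^0(\PP^1,\mathcal O(h_j/2))$ by a double cover $D\to\PP^1$, of dimension $h_j/2+1$.
\end{itemize}
An elliptic piece with $h_j\le2$ is called \emph{small}, and all other pieces are \emph{regular}. An endpoint of $[0,n]$ is \emph{narrow} if $h$ vanishes there and $|h'|\le2$. Small pieces occur only at distance $1$ or $2$ from a narrow endpoint.

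\section{Mumford's Criterion and a Convex Function}\label{sec:criterion}

We write the Chow weight as the difference between a sum of weights and an integral over a polygon. We then compare the two on a single slice and on a single strip.

\subsection{The Numerical Criterion}
A one-parameter subgroup gives an increasing filtration $F_t$ of $H$, where $F_t$ is spanned by the eigenvectors of weight at most $t$. Let $W$ be the sum of the weights. We give subquotients of $H$ the induced filtrations, so that the weights of $H_V$ are those of all its pieces.

Let $R=\bigoplus R_k$ be the ring generated by $H_V$. For $0\ne s\in R_k$, let $\wt(s)$ be the least $t$ such that $s$ is a sum of products of $k$ sections with total weight at most $t$. The sum of the weights of $R_k$ has the form $e_Vk^3/6+O(k^2)$. By Mumford's criterion \cite[Theorem~2.9, Proposition~2.11]{Mum}, $X$ is Chow semistable if and only if
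\[
 \sum_Ve_V\le\frac{6a}{a+2}\,W
\]
for every filtration. It is stable if and only if the inequality is strict whenever the weights are not all equal.

Fix a general point $o\in D$. Let $\nu(s)\in\ZZ^2$ consist of $\ord_Ds$ and the order at $o$ of the leading term of $s$ along $D$. The points $\nu(s)/k$, for $0\ne s\in R_k$, lie in
\[
 \Pi=\{(x,y):0\le x\le n,\ 0\le y\le h(x)\}.
\]
This polygon has area $(A|_V)^2/2$ and $H_V$ is birational, so $\Pi$ is the Okounkov body of $R$. Let $\Pi_t$ be the closure of $\{\nu(s)/k:\wt(s)\le kt\}$, and put $G(z)=\inf\{t:z\in\Pi_t\}$. The function $G=G_V$ is bounded, convex and lower semicontinuous on $\Pi$. By \cite[Theorem~1.11]{BC}, the rescaled weights of $R_k$ are asymptotically distributed as the values of $G$, so $e_V=6\int_\Pi G$. The inequality to be tested is therefore
\begin{equation}\label{eq:criterion}
 W\ge\Bigl(1+\frac2a\Bigr)\sum_V\int_\Pi G_V .
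\end{equation}

Until Section~\ref{sec:proof} we work on one surface $V$. We translate the weights so that the smallest weight of $H_V$ is $0$, and fix a piece $H_{j_0}$ in which it occurs. We use the following notation:
\begin{align*}
 W_j&=\text{sum of the weights of }H_j, & g_j&=\textstyle\int G(j,y)\,dy,\\
 u_j&=\text{largest weight of }H_j, & m_j&=\textstyle\min_yG(j,y),\\
 v_j(t)&=\dim F_tH_j, & \omega_j&=\textstyle\sup_yG(j,y)-m_j,\\
 \ell_j(t)&=\operatorname{length}\{y:G(j,y)\le t\}, & \alpha_j(t)&=\operatorname{area}\{G\le t,\ x\ge j\}.
\end{align*}
Let $m$ be the piecewise linear interpolation of the $m_j$. It is convex and nonnegative. No weight of $H_j$ is smaller than $m_j$, so $m(j_0)=0$. For $t\ge m_j$, the function $\ell_j$ is concave, and so is $\sqrt{\alpha_j}$ by the Brunn--Minkowski inequality.

\subsection{Moving Parts and Sublevel Sets}

\begin{lemma}\label{lem:sublevel}
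Let $0\ne M\subseteq F_tH_V(j)$, and let $B$ be the moving part of $M$ on a resolution of its base ideal.
\begin{enumerate}
\item We have $\alpha_j(t)\ge B^2/2$.
\item If the image of $M$ in $H_j$ has a moving part of degree $b$, then $\ell_j(t)\ge b$.
\item The smallest weight of $H_0$ is $m_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose $B^2>0$, and let $e$ be the degree of the map given by $M$. Choose $s_1,\dots,s_e$ in some $R_{k_0}$ which are linearly independent over the function field of the image. The space $\sum s_iM^k$ has dimension $B^2k^2/2+O(k)$, and $\nu$ takes that many values on it. After division by $k+k_0$, these values lie in $\{G\le t+\epsilon,\ x\ge j-\epsilon\}$, for any $\epsilon>0$ and large $k$. Counting lattice points proves (1).

For (2), repeat the argument on $D$. Since some piece is very ample, we can choose the $s_i$ of the same order along $D$, with leading terms independent over the function field of the image of $D$. We obtain $bk+O(1)$ values of $\nu$ on one vertical line. The highest and the lowest of them converge, along a subsequence and after rescaling, to points of $\{G\le t,\ x=j\}$ at distance at least $b$.

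For (3), let $w$ be the smallest weight of $H_0$. If $s\in R_k$ has order $i$, every expression of $s$ contains a product with at least $k-i$ factors of order zero. Hence $G(x,y)\ge(1-x)w$, and $m_0\ge w$.
\end{proof}

By (2) and Riemann--Roch on $D$ or $\PP^1$, if $v_j(t)\ge2$ then
\begin{equation}\label{eq:ell}
 \ell_j(t)\ge
 \begin{cases}v_j(t)&\text{for an elliptic piece},\\ 2v_j(t)-2&\text{for a rational piece}.\end{cases}
\end{equation}
In particular, $G(j,\cdot)\le u_j$ unless $h_j=1$.

\subsection{Estimates on Slices and Strips}
Put $\sigma_j=W_j-g_j$ for an elliptic piece, and $\sigma_j=W_j-g_j/2-m_j$ for a rational piece.

\begin{lemma}\label{lem:slice}
For a regular piece, $\omega_j\le u_j-m_j\le6\sigma_j$. For a small piece, $\sigma_j\ge0$ if $h_j=2$, and $\sigma_j\ge-\omega_j/2$ if $h_j=1$.
\end{lemma}

\begin{proof}
Let $w_1\le w_2\le\cdots$ be the weights of $H_j$. Suppose the piece is elliptic and $h_j\ge2$. Then $\sigma_j=\int_{m_j}^{u_j}(\ell_j-v_j)$. By concavity and \eqref{eq:ell}, the mean of $\ell_j$ is at least $1$ on $[m_j,w_2]$, and at least $i+\frac12$ on $[w_i,w_{i+1}]$ for $i\ge2$. Putting $b=w_2-m_j$ and $c=u_j-w_2$, we get $\sigma_j\ge c/2$. The mean of $\ell_j$ on $[m_j,u_j]$ is at least $h_j/2$, so also
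\[
 \sigma_j\ge\frac{h_j}2(b+c)-b-(h_j-1)c=\frac{h_j-2}2(b-c).
\]
For $h_j\ge3$ it follows that $b+c=2c+(b-c)\le6\sigma_j$.

For a rational piece, $\sigma_j=\int_{m_j}^{u_j}(\ell_j/2-v_j+1)$. The integrand is at least $1$ on $[m_j,w_1)$ and has mean at least $\frac12$ on each $[w_i,w_{i+1}]$. Thus $\sigma_j\ge(u_j-m_j)/2$.

If $h_j=1$, then $W_j\ge m_j$, and $g_j\le m_j+\omega_j/2$ by convexity.
\end{proof}

\begin{lemma}\label{lem:strip}
If $\tau\ge\max(m_j,m_{j+1})$, then
\[
 \int_0^\tau(\alpha_j-\alpha_{j+1})\ge\int_0^\tau\frac{\ell_j+\ell_{j+1}}2
 +\frac16(m_{j+1}-m_j)\bigl(\ell_{j+1}(\tau)-\ell_j(\tau)\bigr).
\]
In particular,
\begin{equation}\label{eq:strip}
 \int_{j\le x\le j+1}G\le\frac{g_j+g_{j+1}}2-\frac16\int_j^{j+1}h'm',
\end{equation}
and equality holds if $G=m$ on the strip.
\end{lemma}

\begin{proof}
Let $x=j+\lambda$ with $0\le\lambda\le1$, and put $\mu=m_{j+1}-m_j$. For $s\ge0$, convexity shows that the set $\{y:G(x,y)\le m(x)+s\}$ has length at least
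\[
 (1-\lambda)\ell_j(m_j+s)+\lambda\ell_{j+1}(m_{j+1}+s).
\]
Put $\Lambda_i(t)=\int_0^t\ell_i$. Integration over $0\le s\le\tau-m(x)$ gives
\[
 \int(\tau-G(x,y))_+\,dy\ge(1-\lambda)\Lambda_j(\tau-\lambda\mu)+\lambda\Lambda_{j+1}\bigl(\tau+(1-\lambda)\mu\bigr).
\]
Now use $\Lambda_i(\tau+t)\ge\Lambda_i(\tau)+t\ell_i(\tau)$ and integrate over $\lambda$. Taking $\tau$ large gives \eqref{eq:strip}. The case $G=m$ is a direct computation.
\end{proof}

For integers $0\le p<q\le n$, put $c_j=\frac12$ if $j\in\{p,q\}$ and $H_j$ is elliptic, and $c_j=1$ otherwise. Define
\[
 \Gamma[p,q]=\sum_{j=p}^qc_jW_j-\int_{p\le x\le q}G,\qquad
 \Phi[p,q]=\Gamma[p,q]-\frac2a\int_{p\le x\le q}G .
\]
Both are additive under subdivision of the interval. Summing \eqref{eq:strip} gives
\begin{equation}\label{eq:Gamma}
 \Gamma[p,q]\ge\sum_{j=p}^qc_j\sigma_j+\frac16\int_p^qh'm'+\sum_{\substack{j\in\{p,q\}\\H_j\text{ rational}}}m_j .
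\end{equation}

\section{Weight Estimates on One Component}\label{sec:estimates}

We now bound $\Phi[0,p]$ and $\Phi[p,n]$. The first bound involves $\theta$. The second is a positive multiple of the largest weight, up to an error controlled by $m_p$.

\subsection{The Inner Estimate}
Put $\chi_V=1-2T(0)$ if $\xi$ is interior, and $\chi_V=0$ otherwise.

\begin{proposition}\label{prop:inner}
Let $5\le p\le n-5$ or $p=n$. Let $\beta$ be the sum of the second differences of $m$ at the integers at distance $1$, $2$ or $3$ from a narrow endpoint lying in $[0,p]$. Then
\[
 \Phi[0,p]-\chi_Vm_0\ge\frac15\sum_{\substack{j\le p\\ H_j\ \mathrm{regular}}}\sigma_j+\frac16\int_0^p\theta'm'-\frac25\beta-m_p .
\]
If $p=n$, the last term can be omitted. If $\beta=0$ and all these $\sigma_j$ vanish, then $\sigma_j=W_j-h_jm_j\ge0$ for the small pieces with $j\le p$, and these numbers can be added to the right-hand side.
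\end{proposition}

\begin{proof}
Subtracting from \eqref{eq:strip} the equality for $m$ gives
\[
 \int_{x\le p}G\le\int_0^phm+\sum_{j\le p}h_j\omega_j .
\]
By \eqref{eq:theta} and integration by parts,
\[
 \frac16\int_0^ph'm'-\frac2a\int_0^phm=\frac16\int_0^p\theta'm'+(1-2T(0))m_0-(1-2T(p))m_p .
\]
We have $T(n)=0$, and $T(0)=1$ if $H_0$ is rational. Thus \eqref{eq:Gamma} yields
\begin{equation}\label{eq:inner}
 \Phi[0,p]-\chi_Vm_0\ge\sum_{j\le p}\Bigl(c_j\sigma_j-\frac{2h_j}a\omega_j\Bigr)+\frac16\int_0^p\theta'm'-m_p,
\end{equation}
without the last term if $p=n$. By Lemma~\ref{lem:slice}, a regular piece contributes at least $(c_j-o(1))\sigma_j$ to the sum.

Near a narrow endpoint, index the pieces by their distance from it. There $\Pi$ is a triangle with apex the slice $0$, so convexity gives
\[
 \omega_i\le\Bigl(1-\frac i4\Bigr)m_0+\frac i4m_4-m_i+\frac i4\omega_4\qquad(i=1,2).
\]
If $\beta'$ is the contribution of this endpoint to $\beta$, we obtain
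\[
 \omega_1\le\tfrac34\beta'+\tfrac32\sigma_4,\qquad \omega_2\le\beta'+3\sigma_4 .
\]
The small pieces at this endpoint therefore contribute at least $-(\frac38+o(1))\beta'-(\frac34+o(1))\sigma_4$. This proves the inequality. If $\beta'=\sigma_4=0$, then $\omega_1=\omega_2=0$, and the last assertion follows from \eqref{eq:inner}.
\end{proof}

\subsection{The Outer Estimate}

\begin{proposition}\label{prop:outer}
There is an absolute constant $C$ with the following property. Let $\varepsilon>0$, and let $r$ be large in terms of $d$ and $\varepsilon$. If $5\le p\le n-\varepsilon r$ and $U=\max_{j\ge p}u_j$, then
\[
 \Phi[p,n]\ge\frac U{30}-Cm_p .
\]
\end{proposition}

The proof takes up the rest of this section. The region $x\ge p$ of $\Pi$ is the convex hull of its integer slices with $h_j\ne1$, so $0\le G\le U$ there. Hence $\Phi[p,n]\ge\Gamma[p,n]-2U$. Also $|h'|\le9$, and $m$ has total variation at most $2U$ on $[p,n]$. At most one $\sigma_j$ with $j\ge p$ is negative, and it is at least $-U/2$. By \eqref{eq:Gamma},
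\begin{equation}\label{eq:crude}
 \Gamma[p,n]\ge\frac12\sum_{j\ge p}(\sigma_j)_+-\frac72U .
\end{equation}
Let $\eta>0$ be a small absolute constant, to be fixed below, and put $C=6/\eta$. The proposition is immediate if $m_p\ge\eta U$ or $\Gamma[p,n]\ge3U$. We may therefore assume that $U>0$ and
\begin{equation}\label{eq:assume}
 m_p<\eta U,\qquad\Gamma[p,n]<3U,\qquad\sum_{j\ge p}(\sigma_j)_+\le13U .
\end{equation}

By the last bound, there is an integer $J$ with $\eta/2\le(J-p)/(n-p)\le\eta$ and $\sigma_J=o(1)U$. By \eqref{eq:h}, $h_J$ tends to infinity with $r$. Put $\tau=3\eta U$. Convexity gives $m\le2\eta U$ on $[p,J]$, so $u_J\le\tau$ by Lemma~\ref{lem:slice}. Set
\[
 M_t=F_tH_V(J),\qquad\rho(t)=\alpha_J(t)-\dim M_t+\tfrac12v_J(t)+1 .
\]
The dimensions of the pieces show that $\rho(t)=0$ for large $t$, and that $\Gamma[J,n]=\int_0^\infty\rho$. Applying \eqref{eq:Gamma} on $[p,J]$, we get
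\begin{equation}\label{eq:split}
 \Gamma[p,n]\ge\frac12\sum_{j=p}^J\sigma_j-3\tau+\int_0^\infty\rho .
\end{equation}

\subsection{The Contribution of Small Weights}

\begin{lemma}\label{lem:early}
We have $\int_0^\tau\rho\ge-O(\sqrt\eta)\,U$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Put $q=\max(J,j_0)$. We first claim that, for every $t$,
\begin{equation}\label{eq:front}
 \alpha_q+\tfrac12\ell_q\ge\sum_{j\ge q}\min(\ell_j,v_j)-1 .
\end{equation}
We may assume that the largest index $i$ with $v=v_i(t)>0$ satisfies $i\ge q$. The space $F_tH_V(i)$ injects into $H_i$. Suppose $v\ge2$. If this space maps $V$ to a surface, its moving part has $B^2\ge v-2$, and $\ell_i\ge v$. If it maps $V$ to a curve, that curve is rational of degree at least $v-1$ and is dominated by the elliptic curve $D$, so $\ell_i\ge2v-2$. In both cases Lemma~\ref{lem:sublevel} gives $\alpha_i+\ell_i/2\ge v-1$, which is trivial for $v=1$. Since $m$ is nondecreasing on $[q,n]$, the convex set $\{G\le t\}$ meets all the slices from $q$ to $i$. Adding the trapezoids between these slices proves \eqref{eq:front}.

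Suppose $q>J$. On $[J,q]$, the function $m$ is nonincreasing and at most $\tau$. The sequence $\ell_j(\tau)$ is concave there and $\ell_J(\tau)=h_J$, so its increments are at most $h_{J+1}-h_J\le9$. The correction terms of Lemma~\ref{lem:strip} for $J\le j<q$ thus add up to at least $-2\tau$.

Combining this with \eqref{eq:front}, and using $\int_0^\tau(\ell_J-v_J)=\sigma_J$, we find in all cases
\[
 \int_0^\tau\rho\ge-\sum_{j\ge J}\int_0^\tau(v_j-\ell_j)_+-\frac{\sigma_J}2-2\tau .
\]
By \eqref{eq:ell}, an integrand on the right is nonzero only when $\ell_j<1=v_j$. By \eqref{eq:h}, at most $\eta^{-1/2}+1$ indices $j\ge J$ have $h_j<\eta^{-1/2}$, and each contributes at most $\tau$. For any other index, concavity gives $\ell_j(t)\ge1$ once $t-m_j\ge(u_j-m_j)/h_j$. Its contribution is therefore at most $6\sqrt\eta\,\sigma_j$, and we conclude by \eqref{eq:assume}.
\end{proof}

\subsection{Linear Systems without Base Points on the Double Curve}
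Let $S$ be the contraction of $V$ reached for $J<x<J+1$, so that $H_V(J)=H^0(S,P_J)$. For $t\ge\tau$, the space $M_t$ surjects onto $H_J$. It has no base point on $D$ and embeds $D$. As $S$ is rational, it maps $S$ onto a surface. Let $B_t$ be its moving part on a resolution $Y\to S$ which is an isomorphism near $D$, and put $\kappa_t=K_{Y/S}\cdot B_t$.

\begin{lemma}\label{lem:late}
For $t\ge\tau$,
\begin{equation}\label{eq:late}
 \rho(t)\ge\Bigl(\alpha_J(t)-\frac{B_t^2}2\Bigr)+\frac12\min(\kappa_t,h_J-2)\ge0 .
\end{equation}
Moreover, $\int_\tau^\infty\rho\ge(u_j-\tau)/3$ for every $j\ge J$.
\end{lemma}

\begin{proof}
A general curve $Z\in|B_t|$ is smooth and irreducible. Since $K_Y=-D+K_{Y/S}$, its genus $g$ satisfies $2g-2=B_t^2-h_J+\kappa_t$. If $B_t|_Z$ is nonspecial, it has $(B_t^2+h_J-\kappa_t)/2$ independent sections. If it is special, it has at most $B_t^2/2+1$, by Clifford's theorem. As $\dim M_t\le h^0(B_t|_Z)+1$ and $v_J(t)=h_J$, this and Lemma~\ref{lem:sublevel} prove \eqref{eq:late}.

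Let $t'<t''$ be consecutive elements of the set formed by $\tau$ and the weights of $H_V(J)$ greater than $\tau$. On $[t',t'')$ we have $\rho=\alpha_J-k$ for a constant $k\ge0$. By \eqref{eq:late}, $\alpha_J(t')\ge k$ and $\alpha_J(t'')\ge k+1$. Since $\sqrt{\alpha_J}$ is concave, the mean of $\alpha_J$ on this interval is at least
\[
 \tfrac13\bigl(k+\sqrt{k(k+1)}+k+1\bigr)\ge k+\tfrac13 .
\]
Summation proves the second assertion.
\end{proof}

\subsection{Counting Fixed Parts}
The next lemma adapts \cite[Proposition~3.4 and Lemma~4.4]{Li}.

\begin{lemma}\label{lem:count}
The systems $M_t$ with $t\ge\tau$ have $O(r)$ distinct fixed divisors on $S$.
\end{lemma}

\begin{proof}
The fixed divisors decrease with $t$, and each is contained in a member of $|P_J|$. It suffices to find an integral ample divisor whose intersection with $P_J$ is $O(r)$.

Let $x$ be the midpoint of the maximal interval of linearity of $h$ containing $[J,J+1]$. The class $Q=(12/r)P_x$ is integral, nef and big on $S$, and $Q\cdot P_J=O(r)$. Since $P_{x'}$ is nef on $S$ for $x'$ on both sides of $x$, a curve orthogonal to $Q$ is orthogonal to $D$ and to $P_J$. Such curves form an ADE configuration, of rank at most $18$ because $K_S^2\ge-9$. Let $Z_0$ be the sum of its positive roots. It has degree $-2$ on each curve of the configuration, and $-Z_0^2$ is bounded by an absolute constant.

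Any other curve $Z$ has $Q\cdot Z\ge1$, and $Z^2\ge-9$ by adjunction. The Hodge index theorem gives
\[
 (Z_0\cdot Z)^2\le-Z_0^2\Bigl(\frac{(Q\cdot Z)^2}{Q^2}-Z^2\Bigr)\le-10Z_0^2\,(Q\cdot Z)^2 .
\]
By the Nakai--Moishezon criterion, $kQ-Z_0$ is ample for an absolute constant $k$. Its intersection with $P_J$ is $kQ\cdot P_J$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
By \eqref{eq:split} and Lemma~\ref{lem:early}, we can fix $\eta\le1/1200$ so that
\begin{equation}\label{eq:gain}
 \Gamma[p,n]\ge\frac12\sum_{j=p}^J\sigma_j+\int_\tau^\infty\rho-\frac U{100}.
\end{equation}
Let $U=u_j$. If $j<J$, then $\sigma_j\ge(U-\tau)/6$ by Lemma~\ref{lem:slice}. If $j\ge J$, we apply Lemma~\ref{lem:late}. Either way $\Gamma[p,n]\ge U/15$. This proves the proposition when $\int_{x\ge p}G\le aU/60$.

Suppose that $\int_{x\ge p}G>aU/60$. By concavity of $h$, the strip $p\le x\le J$ has area at most $2\eta a$. Hence
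\[
 \int_0^U\bigl(\alpha_J(U)-\alpha_J(t)\bigr)\,dt=\int_{x\ge J}G\ge\frac{aU}{100}.
\]
Put $t_1=U/200\ge2\tau$. Since $\alpha_J\le a$, it follows that $\alpha_J(U)-\alpha_J(t_1)\ge a/200$. By concavity, $\sqrt{\alpha_J}$ has slope at least $\sqrt a/(400U)$ on $[\tau,t_1]$.

Consider $t\in[\tau,t_1]$ with $\rho(t)\le2000$. By \eqref{eq:late}, both $\kappa_t$ and $\alpha_J(t)-B_t^2/2$ are bounded. Let $Z_t$ be the fixed divisor of $M_t$. The number $\kappa_t$ is the sum of the multiplicities of the remaining base points, including infinitely near ones. Thus
\[
 0\le(P_J-Z_t)^2-B_t^2\le\kappa_t^2 .
\]
By Lemma~\ref{lem:count}, $\alpha_J(t)$ lies in a set of measure $O(r)$, and so $\sqrt{\alpha_J(t)}$ lies in a set of measure $O(\sqrt r)$. The bound on the slope shows that these $t$ have measure $o(1)U$. Therefore
\[
 \int_\tau^{t_1}\rho\ge2000\Bigl(\frac1{400}-o(1)\Bigr)U>4U .
\]
By \eqref{eq:gain}, this contradicts the assumption $\Gamma[p,n]<3U$.
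\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

We combine the two estimates by cutting near $j_0$, and then add the contributions of the components. The case of equality is used for the period map.

\subsection{Summation of the Estimates}

\begin{proposition}\label{prop:component}
Suppose that $\xi$ maximizes $\Theta$. Then $\Phi[0,n]\ge\chi_Vm_0$. If equality holds, then every weight of $H_j$ equals $m_j$, and $m$ is a nonnegative combination of functions $(k-x)_+$ with $0<k\le n$ and $\theta(k)=\theta(0)$.
\end{proposition}

\begin{proof}
Put $\gamma_k=\theta(0)-\theta(k)\ge0$. Write $m=m^-+m^+$, where
\[
 m^-=\sum_{0<k\le j_0}\beta_k^-(k-x)_+,\qquad m^+=\sum_{j_0\le k<n}\beta_k^+(x-k)_+,\qquad\beta_k^\pm\ge0 .
\]
The second difference of $m$ at $k$ is $\beta_k^-+\beta_k^+$, and
\[
 \int_0^n\theta'(m^-)'=\sum\beta_k^-\gamma_k,\qquad
 \int_0^n\theta'(m^+)'=\sum\beta_k^+(\gamma_k-\gamma_n).
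\]
If $0$ is a narrow endpoint, \eqref{eq:theta} gives $\gamma_k\ge3.9$ for $k=1,2,3$.

Let $-\delta$ be the slope of $h$ at $n$. If $\delta\ge6$, then $\theta'(n)\le0$. Since $\theta$ is strictly convex on its last segment, $\gamma_n>0$ in this case. Only finitely many functions $f$ occur, so there is $c=c(d)>0$ such that, for all sufficiently small $\varepsilon$,
\begin{itemize}
\item if $\delta\le5$, then $\theta'\ge5.9-\delta$ on $[n-\varepsilon r,n]$;
\item if $\delta\ge6$, then $\gamma_k\ge cr$ for $k\ge n-\varepsilon r$.
\end{itemize}
We fix such an $\varepsilon=\varepsilon(d)$ with $(C+5)\varepsilon<c/50$.

\emph{Case 1: $\delta\le5$ and $j_0>n-\varepsilon r$.} Here $\gamma_k-\gamma_n>0$ for $j_0\le k<n$. If $n$ is narrow, then $\gamma_k\ge\gamma_k-\gamma_n\ge3.9$ for $n-3\le k<n$. As $\gamma/6-2/5\ge\gamma/20$ for $\gamma\ge3.9$, Proposition~\ref{prop:inner} with $p=n$ gives
\[
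 \Phi[0,n]-\chi_Vm_0\ge\frac15\sum_{H_j\ \mathrm{regular}}\sigma_j+\frac1{20}\sum\beta_k^-\gamma_k+\frac1{20}\sum\beta_k^+(\gamma_k-\gamma_n)\ge0 .
\]

\emph{Case 2: $\delta\ge6$ or $j_0\le n-\varepsilon r$.} Take $p=\min\{\max(j_0,5),\lfloor n-\varepsilon r\rfloor\}$. Since $|\theta'|\le15$, we have
\[
 \int_0^p\theta'm'\ge\sum\beta_k^-\gamma_k-15m_p .
\]
Also $\beta_1^++\beta_2^++\beta_3^+\le m_p$. Adding Propositions~\ref{prop:inner} and~\ref{prop:outer}, we obtain
\[
 \Phi[0,n]-\chi_Vm_0\ge\frac15\sum_{\substack{j\le p\\H_j\ \mathrm{regular}}}\sigma_j+\frac1{20}\sum\beta_k^-\gamma_k+\frac U{30}-(C+5)m_p .
\]
If $p=j_0$, then $m_p=0$. If $p=5>j_0$, then $m_p\le5U/(n-5)$ by convexity. If $p<j_0$, then $\delta\ge6$ and
\[
 m_p\le(\varepsilon r+1)\sum_{k>p}\beta_k^-\le\frac{\varepsilon r+1}{cr}\sum\beta_k^-\gamma_k .
\]
In each case the last term is absorbed by half of the two terms before it. This proves the inequality.

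Suppose equality holds. In Case~1, the $\sigma_j$ of the regular pieces, the $\beta_k^-\gamma_k$ and the $\beta_k^+$ all vanish. In Case~2, the $\beta_k^-\gamma_k$ and the $\sigma_j$ of the regular pieces with $j\le p$ vanish. Moreover $U=0$, so $m^+=0$ and the pieces with $j\ge p$ have all weights zero. In both cases $\beta=0$. Lemma~\ref{lem:slice} and the last assertion of Proposition~\ref{prop:inner} now show that every weight of $H_j$ is $m_j$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Adding a constant $t$ to the weights of $H_V$ adds $\chi_Vt$ to $\Phi_V=\Phi[0,n]$. So Proposition~\ref{prop:component} holds without normalizing the weights, provided a constant is allowed in $m$.

If $\xi$ is an endpoint, then $H=H_V$. If $\xi$ is interior, $F_tH$ injects into the fiber product of $F_tH_{V_-}$ and $F_tH_{V_+}$ over $F_tH_0$, onto which both surject. Thus $W$ is at least the sum of the weights of $H_{V_-}$ and $H_{V_+}$, minus $W_0$. In either case,
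\begin{equation}\label{eq:total}
 W-\Bigl(1+\frac2a\Bigr)\sum_V\int_\Pi G_V\ge\sum_V\Phi_V=\sum_V(\Phi_V-\chi_Vm_0).
\end{equation}
The equality holds because $\sum_V\chi_V=0$ and, by Lemma~\ref{lem:sublevel}(3), $m_0$ does not depend on $V$.

If $\xi$ maximizes $\Theta$, Proposition~\ref{prop:component} gives \eqref{eq:criterion}, so $X$ is semistable. Suppose equality holds in \eqref{eq:criterion} and $m$ is constant on each $V$. Then all weights of $H$ are at least $m_0$ and their sum is $(a+2)m_0$, so they are all equal. If $\xi$ is the only maximizer, equality forces $m$ to be constant. Hence $X$ is stable in that case.

Conversely, let $k>0$ correspond to another vertex, on the side of $V$. Consider the sections which vanish on the other component, if there is one, and have order $j\ge1$ along $D$ on $V$. Give them weight $(k-j)_+$, and give weight $k$ to all other sections. Then $G_V\ge(k-x)_+$, since this function is convex and nonincreasing. The opposite inequality holds on the slices $0$, $k$ and $n$, and hence everywhere. Now \eqref{eq:inner} with $p=n$ and \eqref{eq:total} are equalities, and the left side of \eqref{eq:total} is $(\theta(0)-\theta(k))/6$. So $X$ is unstable if $\theta(k)>\theta(0)$, and is not stable if $\theta(k)=\theta(0)$.
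\qed

\subsection{Extension of the Period Map}

\begin{lemma}\label{lem:j}
Suppose $X=X_\xi$ is Chow semistable, and let $Z$ be the polystable cycle in the closure of its orbit. Then either $Z$ is projectively equivalent to $X$, or $Z$ has a component birational to $E\times\PP^1$. In particular, a given $Z$ arises from only finitely many elliptic curves $E$.
\end{lemma}

\begin{proof}
By \cite[Theorem~1.4]{Kem}, some one-parameter subgroup degenerates $X$ to a translate of $Z$. Since $Z$ is semistable, equality holds in \eqref{eq:criterion}. If the weights are all equal, we are in the first case. Otherwise $m$ is nonconstant on some $V$. By Proposition~\ref{prop:component}, $m$ agrees with a strictly decreasing affine function $\lambda$ exactly on an interval $[0,k]$, with $k\ge r/6$, and $m\ge\lambda$ everywhere.

It follows that $\wt(s)\ge i\lambda(\ord_D(s)/i)$ for $s\in R_i$. Define $q$ by $i\lambda(q/i)=w$. Then sections in $R_i$ of weight at most $w$ have order at least $q$, and those of smaller weight have order greater than $q$. Taking the term of order $q$ therefore defines a ring homomorphism
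\[
 \operatorname{gr}_{\wt}R\longrightarrow\operatorname{gr}_{\ord_D}R .
\]
Its image is the domain generated by $H_0,\dots,H_k$. Two consecutive pieces among these are very ample on $D\cong E$, so the $\operatorname{Proj}$ of the image is birational to $E\times\PP^1$. It is a closed surface in the flat limit of $X$, hence a component of $Z$.

For the last assertion, note that a surface birational to $E\times\PP^1$ determines $E$. In the first case, $E$ is one of the finitely many curves lying over the singular locus of $Z$ on the minimal resolution of its normalization.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BB}]
We take $r_1(d)\ge r_0(d)$, so that $F_{2d}$ is open and dense in $M_{d,r}$ by \cite{Li}. Let $\mathcal G\subset M_{d,r}\times\BB$ be the closure of the diagonal of $F_{2d}$. Since $M_{d,r}$ is normal, it suffices to show that the proper birational morphism $\mathcal G\to M_{d,r}$ has finite fibers.

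Let $z\in M_{d,r}\setminus F_{2d}$, and let $Z$ be the corresponding polystable cycle. The fiber over $z$ lies in the boundary of $\BB$. If it is infinite, it contains infinitely many points $b$ of one open modular curve. For each of them, choose an arc in $\mathcal G$ through $(z,b)$ whose other points correspond to smooth K3 surfaces. After a base change, the arc carries a Type II degeneration. Its elliptic curve has $j$-invariant $j(b)$, where $j$ is the usual finite map on the modular curve \cite{Sca}.

By Theorem~\ref{thm:main}, this degeneration has a semistable limit $X_\xi$. The quotient is separated, so the orbit closure of $X_\xi$ contains $Z$. Thus $Z$ arises from infinitely many elliptic curves, which contradicts Lemma~\ref{lem:j}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:limit}]
The function $\Theta$ and the fillings $X_\xi$ do not depend on $r$, so the first assertion follows from Theorem~\ref{thm:main}. A point of $M_{d,r}$ over $F_{2d}$ lies in $F_{2d}$. A point over an open modular curve is the limit of a Type II degeneration, and is therefore represented by a surface $X_\xi$.
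\end{proof}

\end{document}
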